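\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\med}{med}

\begin{document}

\title[Smooth approximation of Lipschitz mappings]{Infinitely smooth approximation of Lipschitz mappings on $\C(K)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B26, 46T20, 46E15}
\maketitle

\section{Introduction}

This paper contains two approximation theorems for mappings defined on a space $\C(K)$ with the supremum norm. Their starting point is a theorem of H\'ajek and Haydon \cite[Theorem 1]{HH}: if $\C(K)$ has a \emph{bump function} of class $\C^m$, that is, a non-zero $\C^m$ function with bounded support, then it has a Talagrand operator and partitions of unity of that class. This yields uniform approximation of continuous functions, but it presupposes a bump function and gives no bound on the derivative of the approximant. A bump function of class $\C^1$ can exist only if $\C(K)$ is an Asplund space, or equivalently if $K$ is scattered. We show in Theorem~\ref{main} that this necessary condition suffices for a much stronger conclusion: \emph{if $K$ is scattered, then every Lipschitz mapping from $\C(K)$ into any Banach space is a uniform limit of $\C^\infty$ mappings with the same Lipschitz constant}. Moreover, the approximants depend locally on finitely many coordinates.

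The second result, Theorem~\ref{fine}, is a version for open sets and variable error. It shows in particular that, for scattered $K$, \emph{every $\C^1$ mapping from an open subset of $\C(K)$ into a Banach space can be approximated by $\C^\infty$ mappings in the fine $\C^1$ topology}. The corresponding statement for second derivatives is false for every infinite $K$.

Fine $\C^1$ approximation on $c_0$ is due to Moulis \cite{M}, and smooth approximation of Lipschitz mappings on $c_0(\Gamma)$ to H\'ajek and Johanis \cite{HJ1}. In \cite{HJ2} the latter authors transfer their result to other spaces by means of bi-Lipschitz embeddings into $c_0(\Gamma)$. This covers $\C(K)$ for countable $K$, with some loss in the Lipschitz constant. That method cannot reach all scattered compacta, since $\C[0,\omega_1]$ does not even embed uniformly into any $c_0(\Gamma)$ \cite{PHK}. Haydon \cite{H3} constructed $\C^\infty$ bump functions for all compacta arising from trees.

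Our proof has two main steps. We first approximate $f\mapsto\max f$ by a Lipschitz $\C^\infty$ function. Here we use the admissible sets of \cite{HH}, Haydon's idea \cite{H2} of perturbing a supremum by a Talagrand operator, and the usual implicit smoothing of Orlicz type. In our setting the operator and the smooth maximum are each defined in terms of the other, and the work lies in showing that this regress terminates locally. We then approximate the identity of $\C(K)$ by mappings that depend locally on finitely many coordinates. These take the place of the coordinatewise truncation used on $c_0(\Gamma)$ in \cite{HJ1}.

Banach spaces are real, compact spaces are Hausdorff and non-empty, and derivatives are Fr\'echet derivatives. Standard facts about smoothness and Asplund spaces may be found in \cite{DGZ}. Let $F$ map an open subset of $\C(K)$ into a Banach space. We say that $F$ is \emph{LFC at $f$} if there are a neighbourhood $O$ of $f$ and a finite set $S\subseteq K$ such that $F(g)=F(g')$ whenever $g,g'\in O$ agree on $S$. If $F$ is also of class $\C^\infty$ near $f$, we call it \emph{regular at $f$}. When no point is mentioned, the property is to hold everywhere. Smooth functions of finitely many regular functions are regular, as are locally finite sums of regular mappings. As in \cite{HH}, a \emph{Talagrand operator} is a mapping $T:\C(K)\to c_0(K\times\Gamma)$, not necessarily linear, such that every $f\ne0$ has $(Tf)(t,u)\ne0$ for some $(t,u)$ with $|f(t)|=\|f\|$.

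For $a<b$ we fix a $\C^\infty$ function $\phi_{a,b}:\R\to[0,1]$ which is $0$ on $(-\infty,a]$, is $1$ on $[b,\infty)$, and is $2/(b-a)$-Lipschitz.

\section{Admissible sets and their gaps}

Let $K$ be a scattered compact space. We use the following standard facts. The space $K$ is zero-dimensional, and $f(K)$ is countable, hence nowhere dense, for each $f\in\C(K)$. The \emph{height} of $t\in K$ is the ordinal $\alpha$ with $t\in K^{(\alpha)}\setminus K^{(\alpha+1)}$, where $K^{(\alpha)}$ denotes the derived set of order $\alpha$. Every non-empty closed set has points of maximal height, and only finitely many of them.

Following \cite{HH}, choose for each $t$ a clopen neighbourhood $V_t$ all of whose other points have smaller height than $t$, and put $V_A=\bigcup_{t\in A}V_t$. A finite set $A$ is \emph{admissible} if $s\notin V_t$ for all distinct $s,t\in A$. Let $\A$ be the collection of non-empty admissible sets. For admissible $A$ and $f\in\C(K)$ define
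\[
\mu_A(f)=\min_A f,\qquad m_A(f)=\max_{K\setminus V_A}f,\qquad \gamma_A(f)=\mu_A(f)-m_A(f),
\]
with $\min\emptyset=+\infty$ and $\max\emptyset=-\infty$. We call $\gamma_A(f)$ the \emph{gap} of $f$ at $A$.

\begin{lemma}\label{gaps}
Let $f\in\C(K)$.
\begin{enumerate}
\item If $A,B$ are admissible and $A\not\subseteq V_B$, then $\mu_A(f)\le m_B(f)$.
\item For each $d>0$, only finitely many $A\in\A$ satisfy $\gamma_A(f)>d$.
\item For each real $\lambda\le\max f$ there is $A\in\A$ such that $m_A(f)<\lambda\le\mu_A(f)$, and such that $A\not\subseteq V_B$ for every admissible $B$ with $\lambda\le m_B(f)\le\mu_B(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is immediate. We next observe that admissible sets with $A\subseteq V_B$ and $B\subseteq V_A$ are equal. Otherwise take $t$ of maximal height in $A\mathbin{\triangle}B$, say $t\in A\setminus B$. Then $t\in V_s$ for some $s\in B$. This $s$ is higher than $t$, so it also belongs to $A$, contrary to admissibility.

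Together with (1), this shows that the intervals $(m_A(f),\mu_A(f))$, for $A\in\A$ with $\gamma_A(f)>0$, are pairwise disjoint. At most one is unbounded below and the others lie in $[-\|f\|,\|f\|]$. This gives (2).

For (3), let $H=\{f\ge\lambda\}$. There is $A\in\A$ with $A\subseteq H\subseteq V_A$ \cite[Lemma 2]{HH}: select the points $t$ of maximal height in $H$, remove the corresponding sets $V_t$, and repeat until nothing is left. Thus $m_A(f)<\lambda\le\mu_A(f)$. If $B$ is as in the statement, then $B\subseteq H\subseteq V_A$, and $B\ne A$ because $m_B(f)\ge\lambda$. Hence $A\not\subseteq V_B$.
\end{proof}

\section{Smoothing the maximum function on $\C(K)$}

All the smooth functions we need will be derived from the following one.

\begin{proposition}\label{max}
Let $K$ be a scattered compact space and let $\eps>0$. There is a regular $2$-Lipschitz function $M:\C(K)\to\R$ such that
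\[
\max f\le M(f)\le\max f+\eps\qquad(f\in\C(K)).
\]
\end{proposition}

The proof takes up this section. It is by induction on the density $\kappa$ of $K$, the least cardinality of a dense subset. We assume the proposition for all scattered compacta of density less than $\kappa$. This hypothesis is needed only for the next lemma.

\begin{lemma}\label{witness}
Let $H\subseteq K$ be clopen and let $a<b$. There is a regular $24/(b-a)$-Lipschitz function $W:\C(K)\to[0,1]$ such that
\begin{enumerate}
\item $W(f)=1$ if $f\le a$ on $H$;
\item $W$ vanishes near $f$ if $f(K)\cap[a,b]=\emptyset$ and $\max_Hf>b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a dense subset of $K$, well ordered by $\prec$ in type $\kappa$, and put $\ell=(b-a)/4$. For $t\in D\cap H$ let $H_t$ be the closure of $\{s\in D\cap H:s\prec t\}$. If $H_t$ is non-empty, it has density less than $\kappa$. Composing with restriction to $H_t$, we then obtain a regular $2$-Lipschitz function $N_t$ on $\C(K)$ with $\max_{H_t}f\le N_t(f)\le\max_{H_t}f+\ell$. Set
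\[
e_t(f)=\phi_{a+3\ell,b}(f(t))\bigl(1-\phi_{a+\ell,a+2\ell}(N_t(f))\bigr),
\]
omitting the second factor if $H_t$ is empty. Each $e_t$ is regular and $6/\ell$-Lipschitz.

If $s\prec t$, $e_s(f)\ne0$ and $e_t(g)\ne0$, then $f(s)>a+3\ell$ and $g(s)<a+2\ell$. So the supports of the $e_t$ are at mutual distance at least $\ell$. Consequently $W=1-\sum_te_t$ is regular and $6/\ell$-Lipschitz, and takes values in $[0,1]$. Property (1) is clear.

Let $f$ be as in (2). The non-empty open set $H\cap\{f>b\}$ meets $D$; let $t$ be its first element in $D$. All predecessors $s$ of $t$ in $D\cap H$ have $f(s)<a$. Hence $e_t(f)=1$ and $W(f)=0$. Since the conditions on $f$ in (2) define an open set, the proof is complete.
\end{proof}

Let $J_p=[a_p,b_p]$, $p\ge1$, be a list of the non-degenerate compact intervals with rational endpoints in which each of them occurs infinitely often. Define
\[
c_0=\eps,\qquad d_p=\min\Bigl\{\frac{c_{p-1}}{10},\frac{b_p-a_p}3\Bigr\},\qquad c_p=\frac{d_p}{42}\qquad(p\ge1).
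\]
For $A\in\A$ and $p\ge1$ let $W_{A,p}$ be given by Lemma~\ref{witness} for $K\setminus V_A$ and $J_p$. It is $8/d_p$-Lipschitz. Choose also a regular $1$-Lipschitz function $\nu_{A,p}$ with
\[
\mu_A-c_p\le\nu_{A,p}\le\mu_A;
\]
for large $n$, the function $-n^{-1}\log\sum_{t\in A}e^{-nf(t)}$ will do. Finally let $\omega(x)=e^{1-1/x}$ for $x>0$ and $\omega(x)=0$ for $x\le0$. Thus $\omega$ is of class $\C^\infty$, $\omega(1)=1$, and $\omega'>0$ on $(0,\infty)$.

Let $\mathcal T$ be the set of families $T=(T_{A,p})_{A\in\A,\,p\ge1}$ in which $T_{A,p}:\C(K)\to[0,1]$ is $14/d_p$-Lipschitz. It is complete for the metric $\sup_{A,p,f}|T_{A,p}(f)-T'_{A,p}(f)|$. Given $T\in\mathcal T$, put
\[
u_{A,q}=\nu_{A,q}+3c_qT_{A,q}.
\]
These functions are $2$-Lipschitz. For $p\ge0$ and admissible $B$, possibly empty, with $V_B\ne K$, define
\begin{equation}\label{defM}
M_{B,p}(f)=\inf\Bigl\{\lambda\in\R:\ \sum_{q>p}\ \sum_{A\in\A,\ A\not\subseteq V_B}\omega\Bigl(\frac{u_{A,q}(f)-\lambda}{c_q}\Bigr)\le1\Bigr\}.
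\end{equation}
The sum takes values in $[0,\infty]$ and is non-increasing in $\lambda$. For every pair $(A,q)$ occurring in it we have
\begin{equation}\label{lower}
M_{B,p}\ge u_{A,q}-c_q\ge\mu_A+(3T_{A,q}-2)c_q.
\end{equation}
Taking for $A$ the singletons outside $V_B$ and letting $q\to\infty$, we obtain the first inequality in
\begin{equation}\label{bounds}
m_B\le M_{B,p}\le m_B+3c_{p+1}.
\end{equation}
The second follows from Lemma~\ref{gaps}(1). If each number $u_{A,q}(f)$ is changed by at most $\delta$, then the infimum in \eqref{defM} changes by at most $\delta$. In particular $M_{B,p}$ is $2$-Lipschitz.

Now define a new family by $\widetilde T_{B,p}=1$ if $V_B=K$, and otherwise
\begin{equation}\label{defT}
\widetilde T_{B,p}=W_{B,p}\cdot\phi_{d_p,2d_p}(\nu_{B,p}-M_{B,p})\qquad(B\in\A,\ p\ge1).
\end{equation}
This function has Lipschitz constant at most $8/d_p+6/d_p$, so $\widetilde T\in\mathcal T$. Changing $T$ by at most $\delta$ changes $M_{B,p}$ by at most $3c_p\delta$, and hence $\widetilde T_{B,p}$ by at most $\delta/7$. By the contraction principle there is $T\in\mathcal T$ with $\widetilde T=T$. We fix this $T$ from now on.

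When $V_B\ne K$, \eqref{bounds} gives $\gamma_B-d_p\le\nu_{B,p}-M_{B,p}\le\gamma_B$. When $V_B=K$, we have $\gamma_B=\infty$ and $T_{B,p}=W_{B,p}=1$. So in all cases
\begin{equation}\label{cases}
T_{B,p}(f)=0\ \text{ if }\gamma_B(f)\le d_p,\qquad T_{B,p}(f)=W_{B,p}(f)\ \text{ if }\gamma_B(f)\ge3d_p.
\end{equation}
Since $3d_p\le b_p-a_p$, Lemma~\ref{witness}(1) yields
\begin{equation}\label{one}
T_{B,p}(f)=1\quad\text{if }J_p\subseteq(m_B(f),\mu_B(f)).
\end{equation}

We turn to regularity. Call a pair $(A,q)$ occurring in \eqref{defM} \emph{active} for $M_{B,p}$ at $f$ if $u_{A,q}(f)\ge M_{B,p}(f)$.

\begin{lemma}\label{active}
Suppose that $V_B\ne K$ and $m_B(f)\le\mu_B(f)$. If $T_{A,q}$ is regular at $f$ for every pair $(A,q)$ that is active for $M_{B,p}$ at $f$, then $M_{B,p}$ is regular at $f$.
\end{lemma}

\begin{proof}
Write $\lambda_0=M_{B,p}(f)$. By Lemma~\ref{gaps}(3) there is $A\not\subseteq V_B$ with $m_A(f)<m_B(f)\le\mu_A(f)$. By \eqref{one}, $T_{A,q}(f)=1$ for some $q>p$. Hence \eqref{lower} shows that $\eta=(\lambda_0-m_B(f))/3$ is positive.

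Denote by $\Psi(g,\lambda)$ the sum in \eqref{defM}, with $g$ in place of $f$. Suppose that $\|g-f\|<\eta$, that $|\lambda-\lambda_0|<\eta$, and that the term of $\Psi(g,\lambda)$ indexed by some pair $(A,q)$ is non-zero. Then
\[
3c_qT_{A,q}(g)>\lambda-m_B(g)>\eta.
\]
This forces $q\le N$, for an integer $N$ depending only on $\eta$, and also $\gamma_A(g)>d_N$, by \eqref{cases}. If moreover $\|g-f\|<d_N/4$, then $\gamma_A(f)>d_N/2$. By Lemma~\ref{gaps}(2), $\Psi$ therefore reduces to a fixed finite sum near $(f,\lambda_0)$. On a smaller neighbourhood only the active pairs contribute, and these are finite in number by the same estimate.

By continuity, $\Psi(g,M_{B,p}(g))=1$ for $g$ near $f$. Some term of $\Psi(f,\lambda_0)$ is thus positive, so $\partial\Psi/\partial\lambda<0$ at that point. By the finite-dimensional implicit function theorem, $M_{B,p}$ coincides near $f$ with a $\C^\infty$ function of the finitely many active $u_{A,q}$. Each of these is regular at $f$.
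\end{proof}

\begin{lemma}\label{stop}
Every function $T_{A,p}$ is regular.
\end{lemma}

\begin{proof}
Fix $f$, and call $(B,p)$ \emph{singular} if $T_{B,p}$ is not regular at $f$. For a singular pair we have $V_B\ne K$. Further, by \eqref{defT} and \eqref{cases}, $W_{B,p}$ does not vanish identically near $f$, the function $M_{B,p}$ is not regular at $f$, and $d_p\le\gamma_B(f)\le3d_p$. Lemma~\ref{active} then provides a singular pair which is active for $M_{B,p}$ at $f$.

So if there is one singular pair, there is a sequence $(A_j,p_j)$ of them, with $p_1<p_2<\cdots$, in which $(A_{j+1},p_{j+1})$ is active for $M_{A_j,p_j}$ at $f$. Write $\mu_j=\mu_{A_j}(f)$, $m_j=m_{A_j}(f)$ and $M_j=M_{A_j,p_j}(f)$. The bounds on the gap, Lemma~\ref{gaps}(1), \eqref{bounds} and the definition of an active pair give
\[
m_j<\mu_j\le m_j+3d_{p_j},\qquad \mu_{j+1}\le m_j\le M_j\le\mu_{j+1}+3c_{p_{j+1}}.
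\]
Thus $0<\mu_j-\mu_{j+1}\le4d_{p_j}$. As $d_{p+1}\le d_p/2$, the sequence $(\mu_j)$ decreases to a real limit $\lambda$ with $\mu_j\le\lambda+8d_{p_j}$. It follows that
\begin{equation}\label{chain}
\lambda\le m_j<\mu_j\quad\text{and}\quad M_j\le\lambda+9d_{p_{j+1}}\qquad(j\ge1).
\end{equation}

By Lemma~\ref{gaps}(3) there is $A\in\A$ with $m_A(f)<\lambda\le\mu_A(f)$ and $A\not\subseteq V_{A_j}$ for all $j$. Since $f(K)$ is nowhere dense, we may choose $q>p_1$ with
\[
J_q\subseteq(m_A(f),\lambda)\setminus f(K).
\]
Let $j$ satisfy $p_j<q\le p_{j+1}$.

If $q=p_{j+1}$, then $W_{A_{j+1},q}$ vanishes near $f$ by Lemma~\ref{witness}(2), because $J_q$ misses $f(K)$ and $m_{j+1}\ge\lambda>b_q$. This is impossible for a singular pair.

If $q<p_{j+1}$, we use the pair $(A,q)$, which occurs in the definition of $M_{A_j,p_j}$. By \eqref{one} and \eqref{lower},
\[
M_j\ge\mu_A(f)+c_q\ge\lambda+10d_{q+1}\ge\lambda+10d_{p_{j+1}},
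\]
contrary to \eqref{chain}. Hence there are no singular pairs.
\end{proof}

Now take $M=M_{\emptyset,0}$. It is $2$-Lipschitz, it is regular by Lemmas~\ref{active} and~\ref{stop}, and \eqref{bounds} gives $\max f\le M(f)\le\max f+\eps$. This completes the induction and proves Proposition~\ref{max}.

\section{Construction of Lipschitz partitions of unity}

In this section and the next, $K$ is scattered. We begin with cut-off functions for order intervals.

\begin{lemma}\label{cutoff}
Let $y\le z$ in $\C(K)$, let $Q=\{f:y\le f\le z\}$, and let $\delta>0$. There is a regular $8/\delta$-Lipschitz function $\beta:\C(K)\to[0,1]$ which equals $1$ on $Q$ and vanishes at all points at distance at least $\delta$ from $Q$.
\end{lemma}

\begin{proof}
Let $K_2$ be the disjoint union of two copies of $K$. Let $w(f)\in\C(K_2)$ equal $f-z$ on one copy and $y-f$ on the other. The distance from $f$ to $Q$ is the positive part of $\max w(f)$. Take $M$ from Proposition~\ref{max} for $K_2$ and $\delta/2$, and put $\beta(f)=1-\phi_{\delta/2,\delta}(M(w(f)))$.
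\end{proof}

A \emph{pattern} $\pi=(I_1,\dots,I_k;\delta)$ consists of a rational $\delta>0$ and compact intervals with rational endpoints, at mutual distance at least $3\delta$. There are countably many patterns. A \emph{$\pi$-box} is a set
\[
Q=\{f\in\C(K):f(U_i)\subseteq I_i\text{ for }1\le i\le k\},
\]
where $(U_1,\dots,U_k)$ is a partition of $K$ into non-empty clopen sets. Let $\beta_{\pi,Q}$ be the function given by Lemma~\ref{cutoff} for $Q$ and $\delta$. Distinct $\pi$-boxes are at distance at least $3\delta$. So, for fixed $\pi$, the supports of the $\beta_{\pi,Q}$ are at mutual distance at least $\delta$.

\begin{proposition}\label{partition}
Let $\mathcal O$ be a family of open subsets of $\C(K)$, with union $\Omega$. There is a locally finite partition of unity $(\psi_{n,Q})_{n\ge1,\,Q\in\mathcal Q_n}$ on $\Omega$, consisting of regular functions, each supported in a member of $\mathcal O$. For fixed $n$, the functions $\psi_{n,Q}$ have disjoint supports and a common Lipschitz constant $\Lambda_n$.
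\end{proposition}

\begin{proof}
Enumerate the patterns as $(\pi_n)$. Let $\mathcal Q_n$ consist of the $\pi_n$-boxes $Q$ for which the support of $\beta_{\pi_n,Q}$ lies in a member of $\mathcal O$. Put
\[
\beta_n=\sum_{Q\in\mathcal Q_n}\beta_{\pi_n,Q},\qquad\psi_{n,Q}=\beta_{\pi_n,Q}\prod_{i<n}(1-\beta_i).
\]
Each $\beta_n$ is regular and Lipschitz, with values in $[0,1]$. This gives the assertions about regularity, supports and Lipschitz constants.

Let $f\in\Omega$. The nowhere dense compact set $f(K)$ is covered by the interiors of finitely many disjoint, arbitrarily short, compact rational intervals, each meeting $f(K)$. Taking $\delta$ small too, we see that $f$ is interior to a box in some $\mathcal Q_n$. Near $f$ we then have $\beta_n=1$, so the functions with first index greater than $n$ vanish. Only finitely many of the others are non-zero near $f$, and their sum is $1-\prod_{i\le n}(1-\beta_i)=1$.
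\end{proof}

These partitions are used through the following gluing argument, which is familiar from \cite{M} and \cite{HJ2}.

\begin{lemma}\label{glue}
Let $\mathcal O$ and $\Omega$ be as above, let $F$ map $\Omega$ into a Banach space $Y$, and let $\eps:\Omega\to(0,\infty)$ be continuous. Suppose that, for each $O\in\mathcal O$, the restriction $F|_O$ is in the uniform closure of a set $\mathcal G_O$ of $\C^\infty$ mappings on $O$. Then there is a $\C^\infty$ mapping $G:\Omega\to Y$ such that, for every $f\in\Omega$, $\|G(f)-F(f)\|<\eps(f)$ and $DG(f)$ is at distance less than $\eps(f)$ from the convex hull of
\[
\{DH(f):f\in O\in\mathcal O,\ H\in\mathcal G_O\}.
\]
If the sets $\mathcal G_O$ consist of regular mappings, then $G$ is regular.
\end{lemma}

\begin{proof}
Refining the cover, we may suppose that $\eps>\eps_O$ on each $O$, for some constant $\eps_O>0$. Take the partition from Proposition~\ref{partition}. For each $(n,Q)$ choose $O$ containing the support of $\psi_{n,Q}$, and $G_{n,Q}\in\mathcal G_O$ with $\|G_{n,Q}-F\|\le2^{-n}\eps_O/(1+\Lambda_n)$ on $O$. Then $G=\sum\psi_{n,Q}G_{n,Q}$ has the stated smoothness, and $\|G-F\|<\eps$. Since $\sum D\psi_{n,Q}=0$, we have
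\[
DG(f)=\sum\psi_{n,Q}(f)\,DG_{n,Q}(f)+\sum D\psi_{n,Q}(f)\otimes\bigl(G_{n,Q}(f)-F(f)\bigr),
\]
the sums being over those $(n,Q)$ for which $f$ is in the support of $\psi_{n,Q}$. The second sum has at most one term for each $n$, so its norm is less than $\eps(f)$.
\end{proof}

\section{Approximating the identity of $\C(K)$}

The next result will reduce our approximation problems to finite dimensions.

\begin{proposition}\label{identity}
For every $\eps>0$ there is a $(1+\eps)$-Lipschitz LFC mapping $\Phi:\C(K)\to\C(K)$ such that $\|\Phi(f)-f\|\le\eps$ for all $f$.
\end{proposition}

We shall obtain $\Phi(f)$ by collapsing short intervals around the values of $f$. For this, the values must be listed in a way that depends well on $f$. We write $\med$ for the median of three real numbers. It is $1$-Lipschitz for the maximum norm on $\R^3$.

\begin{lemma}\label{values}
There is a sequence of $1$-Lipschitz LFC functions $\sigma_n:\C(K)\to\R$ such that $f(K)\subseteq\{\sigma_n(f):n\ge1\}$ for every $f\in\C(K)$.
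\end{lemma}

\begin{proof}
Let $\pi=(I_1,\dots,I_k;\delta)$ be a pattern and let $\lambda$ be rational. For each $\pi$-box $Q$, choose a point $t_Q$ of maximal height in the corresponding set $U_1$. Define
\[
\sigma_{\pi,\lambda}(f)=\lambda+\sum_Q\med\Bigl(-\frac\delta8\beta_{\pi,Q}(f),\ f(t_Q)-\lambda,\ \frac\delta8\beta_{\pi,Q}(f)\Bigr).
\]
Each summand is $1$-Lipschitz and LFC, and locally all but at most one of them vanish. So $\sigma_{\pi,\lambda}$ is LFC and locally $1$-Lipschitz, hence $1$-Lipschitz. Let $(\sigma_n)$ enumerate these functions.

Given $f$ and $s\in f(K)$, let $\alpha$ be the maximal height of a point of $f^{-1}(s)$. Then $s$ is outside the compact set $f(K^{(\alpha+1)})$. For a sufficiently short compact interval $I_1$ containing $s$, the set $U_1=f^{-1}(I_1)$ therefore misses $K^{(\alpha+1)}$ and meets $K^{(\alpha)}$ in a finite set. Shortening $I_1$ further, we arrange that $f=s$ on this finite set. We may take the endpoints of $I_1$ to be rational and outside $f(K)$. Adding at most two intervals to cover $f(K)\setminus I_1$, we obtain a pattern $\pi$ and a $\pi$-box $Q$ containing $f$, with $f(t_Q)=s$. If $\lambda$ is rational and $|\lambda-s|\le\delta/8$, then $\sigma_{\pi,\lambda}(f)=s$.
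\end{proof}

\begin{proof}[Proof of Proposition~\ref{identity}]
Choose positive numbers $r_1>r_2>\cdots$ with
\[
\sum_{n\ge1}r_n\le\eps,\qquad\sum_{n\ge2}64n\,r_n/r_{n-1}\le\eps.
\]
Define $h_n:\C(K)\times\R\to\R$ by $h_0(f,x)=x$ and
\[
h_n(f,x)=\med\bigl(h_{n-1}(f,x)-r_n,\ h_{n-1}(f,\sigma_n(f)),\ h_{n-1}(f,x)+r_n\bigr).
\]
We have $|h_n-h_{n-1}|\le r_n$, and $h_n$ depends on $f$ only through $\sigma_1(f),\dots,\sigma_n(f)$. By induction,
\[
|h_n(f,x)-h_n(g,y)|\le\max\{\|f-g\|,|x-y|\}.
\]
In particular $h_n(f,x)=h_{n-1}(f,\sigma_n(f))$ when $|x-\sigma_n(f)|\le r_n$. Since $h_n(f,\cdot)$ is a function of $h_{n-1}(f,\cdot)$, it is constant on each interval $[\sigma_i(f)-r_i,\sigma_i(f)+r_i]$ with $i\le n$.

Define $\Phi_n,v_n:\C(K)\to\C(K)$ by
\[
\Phi_n(f)(t)=h_n(f,f(t)),\qquad v_n(f)(t)=\min_{i\le n}\frac{|f(t)-\sigma_i(f)|}{r_i}.
\]
The mapping $\Phi_n$ is $1$-Lipschitz and within $\eps$ of the identity, while $v_n$ is $2/r_n$-Lipschitz. By Lemma~\ref{values} and Dini's theorem, $\|v_n(f)\|\to0$ for each $f$.

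We claim that $\Phi_n$ is LFC at $f$ whenever $\rho=\|v_n(f)\|<1$. For each $t\in K$ choose $i(t)\le n$ with $|f(t)-\sigma_{i(t)}(f)|\le\rho r_{i(t)}$. If $2\|g-f\|<(1-\rho)r_n$, then $|g(t)-\sigma_{i(t)}(g)|\le r_{i(t)}$, and so
\[
\Phi_n(g)(t)=h_n(g,\sigma_{i(t)}(g))\qquad(t\in K).
\]
Thus, near $f$, $\Phi_n(g)$ is determined by $\sigma_1(g),\dots,\sigma_n(g)$. This proves the claim.

By Lemma~\ref{cutoff} there is a regular $32$-Lipschitz function $\beta:\C(K)\to[0,1]$ with $\beta(v)=1$ for $\|v\|\le1/4$ and $\beta(v)=0$ for $\|v\|\ge1/2$. Then $\beta\circ v_n$ is $64/r_n$-Lipschitz. It is LFC because $\beta$ is LFC, $v_n$ is continuous, and each function $f\mapsto v_n(f)(t)$ is LFC. Put
\[
P_n=\prod_{1\le i<n}(1-\beta\circ v_i),\qquad w_n=P_n-P_{n+1}=(\beta\circ v_n)P_n,\qquad\Phi=\sum_{n\ge1}w_n\Phi_n.
\]
Near any given point, the $P_n$ vanish from some index on. So $(w_n)$ is a locally finite partition of unity, and $\|\Phi(f)-f\|\le\eps$. The term $w_n\Phi_n$ vanishes near $f$ if $\|v_n(f)\|>1/2$, and is LFC at $f$ if $\|v_n(f)\|<1$. Hence $\Phi$ is LFC.

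Finally, summation by parts gives
\begin{align*}
\Phi(f)-\Phi(g)={}&\sum_{n\ge1}w_n(f)\bigl(\Phi_n(f)-\Phi_n(g)\bigr)\\
&+\sum_{n\ge2}\bigl(P_n(f)-P_n(g)\bigr)\bigl(\Phi_n(g)-\Phi_{n-1}(g)\bigr).
\end{align*}
The first sum has norm at most $\|f-g\|$. Since $\Lip P_n\le64n/r_{n-1}$, the second has norm at most $\eps\|f-g\|$.
\end{proof}

\section{Approximation with control of the derivative}

We can now prove the two theorems. Recall that a regular mapping is of class $\C^\infty$ and depends locally on finitely many coordinates.

\begin{theorem}\label{main}
For a compact space $K$ the following are equivalent:
\begin{enumerate}
\item $K$ is scattered;
\item $\C(K)$ has a bump function of class $\C^1$;
\item $\C(K)$ has a Lipschitz Talagrand operator with regular coordinates;
\item every open cover of $\C(K)$ has a subordinate locally finite partition of unity consisting of regular Lipschitz functions;
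\item for every Banach space $Y$, every $L$-Lipschitz mapping $F:\C(K)\to Y$ and every $\eps>0$, there is a regular $L$-Lipschitz mapping $G:\C(K)\to Y$ with $\|G(f)-F(f)\|\le\eps$ for all $f\in\C(K)$.
\end{enumerate}
\end{theorem}

We shall deduce (5) from a local statement. Let $B(f,r)$ be the open ball with centre $f$ and radius $r$, and write $\lip F(f)=\lim_{r\downarrow0}\Lip(F|_{B(f,r)})$.

\begin{theorem}\label{fine}
Let $K$ be a scattered compact space and let $\Omega\subseteq\C(K)$ be open. Let $F$ map $\Omega$ into a Banach space $Y$, and let $\eps:\Omega\to(0,\infty)$ be continuous.
\begin{enumerate}
\item If $\lip F\le\lambda$ for a continuous function $\lambda:\Omega\to\R$, there is a regular mapping $G:\Omega\to Y$ such that
\[
\|G(f)-F(f)\|<\eps(f),\qquad\|DG(f)\|<\lambda(f)+\eps(f)\qquad(f\in\Omega).
\]
\item If $F$ is of class $\C^1$, there is a $\C^\infty$ mapping $G:\Omega\to Y$ such that
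\[
\|G(f)-F(f)\|<\eps(f),\qquad\|DG(f)-DF(f)\|<\eps(f)\qquad(f\in\Omega).
\]
\end{enumerate}
\end{theorem}

Both parts rest on approximation in a ball.

\begin{lemma}\label{ball}
Let $K$ be scattered, let $F:B(f_0,2r)\to Y$ be $L$-Lipschitz, and let $L'>L$. On $B(f_0,r)$, the mapping $F$ is a uniform limit of regular mappings $G$ with $\|DG\|\le L'$.
\end{lemma}

\begin{proof}
Let $0<\tau<r$, and take $\Phi$ from Proposition~\ref{identity} with $\tau$ in place of $\eps$. On $B(f_0,r)$ the mapping $F_1=F\circ\Phi$ is LFC, is $L(1+\tau)$-Lipschitz, and is within $L\tau$ of $F$.

Each point $f$ of this ball has a neighbourhood $B(f,2s)\subseteq B(f_0,r)$ on which $F_1$ is determined by the coordinates in a non-empty finite set $S$. Partition $K$ into clopen sets containing one point of $S$ each. Extension by constants on these sets is a linear isometry $E:\ell^\infty(S)\to\C(K)$. Put $H(x)=F_1(f+Ex)$ for $\|x\|<2s$. Then $H$ is $L(1+\tau)$-Lipschitz, and $F_1(g)=H((g-f)|_S)$ on $B(f,2s)$. Convolving $H$ with smooth probability densities of small support on $\R^S$, we see that on $B(f,s)$ the mapping $F_1$ is a uniform limit of regular $L(1+\tau)$-Lipschitz mappings.

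Lemma~\ref{glue} now gives a regular $G$ on $B(f_0,r)$ with $\|G-F\|\le(L+1)\tau$ and $\|DG\|\le L(1+\tau)+\tau$. Since $\tau$ may be arbitrarily small, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fine}]
(1) Given $f_0\in\Omega$, choose $L,L'$ with
\[
\lambda(f_0)<L<L'<\lambda(f_0)+\eps(f_0)/2.
\]
Take a ball $B(f_0,2r)\subseteq\Omega$ on which $F$ is $L$-Lipschitz and $L'<\lambda+\eps/2$. By Lemma~\ref{ball}, on $B(f_0,r)$ the mapping $F$ is a uniform limit of regular mappings $H$ with $\|DH\|<\lambda+\eps/2$. Apply Lemma~\ref{glue} to these balls, with $\eps/2$ in place of $\eps$.

(2) Given $f_0\in\Omega$, put $L=\eps(f_0)/8$ and $R=DF(f_0)$. Take a ball $B(f_0,2r)\subseteq\Omega$ on which $\|DF-R\|\le L$ and $\eps>6L$. On this ball $F-R$ is $L$-Lipschitz. Apply Lemma~\ref{ball} to $F-R$ with $L'=2L$, and add $R$ to the approximants. We find that on $B(f_0,r)$ the mapping $F$ is a uniform limit of $\C^\infty$ mappings $H$ with $\|DH-DF\|\le3L<\eps/2$. Lemma~\ref{glue}, with $\eps/2$, finishes the proof.
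\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $K$ is scattered. Proposition~\ref{partition} gives (4). For (3), use the functions $T_{A,p}$ of Section~3 and set
\[
(Tf)(t,A,p,s)=c_p\,\chi_A(t)\,T_{A,p}(sf)\qquad(t\in K,\ A\in\A,\ p\ge1,\ s=\pm1).
\]
The coordinates are regular and $1/3$-Lipschitz. For given $f$ and $p$, only finitely many of them are non-zero, by \eqref{cases} and Lemma~\ref{gaps}(2). As $c_p\to0$, the mapping $T$ takes values in $c_0$. Given $f\ne0$, choose $s$ with $\max(sf)=\|f\|$, and apply Lemma~\ref{gaps}(3) to $sf$ with $\lambda=\|f\|$. For the resulting $A$ we have $|f|=\|f\|$ on $A$, and $T_{A,p}(sf)=1$ for some $p$ by \eqref{one}. So $T$ is a Talagrand operator.

For (5) we may suppose $L>0$. Take $0<\eta<1$ with $2L\eta\le\eps$. Put $\theta(x)=x-\eta\tanh x$ and $F_1(f)=F(\theta\circ f)$. Then $\|F_1-F\|\le L\eta$. Since $\theta'(x)=1-\eta/\cosh^2x$, we have
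\[
\lip F_1(f)\le L-\eps_1(f),\qquad\text{where }\eps_1(f)=L\eta/\cosh^2\|f\|.
\]
Theorem~\ref{fine}(1), applied to $F_1$ with $\lambda=L-\eps_1$ and error $\eps_1$, gives a regular $G$ with $\|DG\|<L$ and $\|G-F\|\le2L\eta$ everywhere. This proves (5).

Conversely, (3) implies (2) by \cite[Theorem 1]{HH}. Condition (4) gives a bump function when applied to a cover by balls. Condition (5) gives a smooth function $G$ within $1/4$ of the norm, and then $1-\phi_{1/4,1/2}\circ G$ is a bump function. Finally, (2) implies that $\C(K)$ is an Asplund space, and hence that $K$ is scattered \cite{DGZ}.
\end{proof}

\section{Remarks}

Theorem~\ref{fine}(2) has no analogue of order two when $K$ is infinite. In that case $\C(K)$ contains $c_0$, which by a theorem of Wells \cite{W} has no bump function with Lipschitz derivative. Suppose that real functions $F,G$ of class $\C^2$ on $\C(K)$ satisfy $|F(f)-G(f)|\le(1+\|f\|)^{-1}$ and $\|D^2(F-G)\|\le1$. Then $D(F-G)$ is bounded as well. If $F\ne G$, composing $F-G$ with a suitable cut-off and restricting to a translate of $c_0$ produces such a bump function. Hence $F=G$.

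In Theorem~\ref{main}(5), real analytic approximants need not exist. For uncountable $\Gamma$, every analytic function on $c_0(\Gamma)$ is constant on some coordinate axis, because its Taylor polynomials at $0$ are weakly sequentially continuous. It therefore cannot approximate the norm uniformly. Nor can the approximants of the norm always be taken to be norms: Haydon \cite{H1} found a scattered $K$ for which $\C(K)$ has no equivalent G\^ateaux differentiable norm.

Our results supply the approximation hypothesis of the Whitney-type extension theorems in \cite{JS} and \cite{JZ}. Let $K$ be scattered, let $A\subseteq\C(K)$ be closed, and let the Banach space $Y$ be an absolute Lipschitz retract. By Theorem~\ref{fine} and \cite[Theorem 1]{JZ}, a mapping $A\to Y$ has a $\C^1$ extension to $\C(K)$ whenever it admits a continuous choice of strict derivatives relative to $A$.

Real Lipschitz functions extend from subsets without increase of the constant, so the real-valued case of Theorem~\ref{main}(5) passes to every subspace of $\C(K)$. If $\C(K)$ is given an equivalent norm $N$ with $\|\cdot\|\le N\le C\|\cdot\|$, the theorem yields approximants whose Lipschitz constant for $N$ is at most $C$ times that of the given mapping. We have not determined whether this factor can be removed.

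\end{document}
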